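\documentclass{amsart}
\usepackage{amssymb}

\def\bC{\mathbf{C}}\def\bR{\mathbf{R}}\def\bZ{\mathbf{Z}}\def\bF{\mathbf{F}}
\def\bU{\mathbf{U}}\def\bE{\mathbf{E}}\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}
\def\fH{\mathfrak{H}}\def\fP{\mathfrak{P}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}\def\cM{\mathcal{M}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}
\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}\def\dd{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Empirical Measures and Lattice Gauge Fields]{Empirical Measures and Lattice Gauge Fields:\\ The 't Hooft Limit in Real Time at All Couplings}
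\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamiltonian $U(N)$ lattice gauge theory in space dimension $d\ge2$, started from the electric vacuum. We prove that the connected real-time correlation functions of $k$ Wilson loops have an asymptotic expansion to all orders in the powers $N^{2-2k-2j}$, for every value of the 't Hooft coupling, on every bounded time interval, and uniformly in the volume. The limit of a Wilson loop is given by a master field: $d$ unitary operators which solve the classical lattice Yang--Mills equations with explicit initial data. This limit is the same on all tori. We also obtain a Lieb--Robinson bound with prefactor $N^{-2}$ and velocity independent of $N$. The proofs use a version, for gauge fields, of the quantum empirical measure of Golse and Paul.
\end{abstract}


\maketitle

\section{Introduction and Main Result}

\subsection{The Large $N$ Limit of Lattice Gauge Theory}

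Gauge theories are expected to simplify when the number $N$ of colors is large. Three predictions make this precise. According to 't Hooft \cite{tHooft}, the connected correlation function of $k$ normalized Wilson loops has an expansion in the powers $N^{2-2k-2j}$, where $j$ is the genus of a surface. According to Witten \cite{Witten}, the limit is described by a single configuration, called the master field. According to Eguchi and Kawai \cite{EK}, it does not depend on the volume, so that it can be computed on a lattice with one site.

In two space-time dimensions, where the theory is exactly solvable, the master field has been constructed rigorously: see \cite{Levy,DN}. In higher dimensions, the published results on the Euclidean lattice theory assume that the coupling is strong. Under this assumption, Chatterjee \cite{Chatterjee} proved the existence of the limit, and Chatterjee and Jafarov \cite{CJ} obtained the $1/N$ expansion. An explicit range of couplings for the factorization of Wilson loops is given in \cite{SZZ}. The heat kernel action was treated recently in \cite{Lemoine}, again at strong coupling.

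Much less is known in real time, that is, for the Hamiltonian of Kogut and Susskind \cite{KS}. The case of one plaquette can be solved \cite{JS}. Yaffe \cite{Yaffe} argued that the large $N$ dynamics is a classical Hamiltonian flow. The idea that the master field is an operator solution of the classical field equations is also old. It is developed by Halpern and Schwartz \cite{HS}, who assume factorization, and by Aref'eva and Volovich \cite{AV}, who work order by order in perturbation theory. To our knowledge, even the existence of the limit of one Wilson loop has not been proved for the real-time dynamics on a lattice of dimension $d\ge2$.

\smallskip
Theorem \ref{T-Main} below proves all three predictions for this dynamics, started from the electric vacuum. Neither the coupling nor the time is assumed to be small. We first fix some notation.

Let $d\ge2$, $L\ge1$ and $\Lambda:=(\bZ/L\bZ)^d$. The set of links is $\cE:=\Lambda\times\{1,\dots,d\}$. The link $e=(x,\mu)$ is a step from $x$ to $x+\hat\mu$, in the direction $\mu$. Its formal inverse $e^{-1}$ is the step back, in the direction $-\mu$. A path is determined by its base point and its directions. For $|\mu|\ne|\nu|$, the plaquette $p(x,\mu,\nu)$ is the closed path based at $x$ with directions $\mu,\nu,-\mu,-\nu$.

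Let $\fH_N:=L^2(U(N)^\cE)$, with the normalized Haar measure. The electric vacuum $\Omega$ is the constant function $1$, and $\la A\ra:=\la\Omega,A\Omega\ra$. We denote by $U_e$ the multiplication by the matrix $g_e\in U(N)$, which is a unitary operator on $\bC^N\otimes\fH_N$. We set $U_{e^{-1}}:=U_e^*$, and $U_\gamma:=U_{e_1}\cdots U_{e_m}$ for a path $\gamma$ with steps $e_1,\dots,e_m$. The normalized trace over $\bC^N$ is $\tr:=\frac1N\Tr$. It maps operators on $\bC^N\otimes\fH_N$ to operators on $\fH_N$, and does not increase the norm.

Let $(T_\alpha)$ be a basis of the Hermitian $N\times N$ matrices such that $\Tr(T_\alpha T_\beta)=\delta_{\alpha\beta}$, and let
$$
X_e^\alpha\psi(g):=-i\tfrac{\mathrm d}{\mathrm ds}\psi(\dots,e^{isT_\alpha}g_e,\dots)\big|_{s=0}\,.
$$
The Kogut--Susskind Hamiltonian is
\be\label{Ham}
H_N(t):=\tfrac12a(t)\cK-b(t)N^2\Phi\,,
\ee
where
$$
\cK:=\frac1N\sum_{e,\alpha}(X_e^\alpha)^2\,,\qquad\Phi:=\sum_{x\in\Lambda}\sum_{1\le\mu\ne\nu\le d}\tr U_{p(x,\mu,\nu)}\,.
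$$
Throughout the paper, $a$ and $b$ are continuous real functions with $|a|\le\ba$ and $|b|\le\bb$. The usual case is $a=\lambda$, $b=1/\lambda$, where $\lambda$ is the 't Hooft coupling. Let $S(t)$ solve $i\partial_tS=H_N(t)S$ with $S(0)=I$, and write $A(t):=S(t)^*AS(t)$.

A \emph{loop} $\gamma$ of length $m$ is a closed path $e_1\cdots e_m$, with directions $\mu_1,\dots,\mu_m$, together with times $t_1,\dots,t_m$. The corresponding Wilson loop, in the temporal gauge, is
$$
W_\gamma:=\tr\big(U_{e_1}(t_1)\cdots U_{e_m}(t_m)\big)\,.
$$
The connected correlation function $\kappa_k(A_1,\dots,A_k)$ is the coefficient of $z_1\cdots z_k$ in $\log\la(1+z_1A_1)\cdots(1+z_kA_k)\ra$.

Finally we define the master field. Consider the system
\be\label{YM}
\dot u_\mu=ia\,\eps_\mu u_\mu\,,\qquad\dot\eps_\mu=ib\,F_\mu(u)\,,\qquad1\le\mu\le d\,,
\ee
for unitary operators $u_\mu$ and self-adjoint operators $\eps_\mu$, where $u_{-\mu}:=u_\mu^*$ and
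$$
F_\mu(u):=\sum_{\substack{1\le|\nu|\le d\\|\nu|\ne\mu}}\big(u_\mu u_\nu u_{-\mu}u_{-\nu}-u_\nu u_\mu u_{-\nu}u_{-\mu}\big)\,.
$$
Let $\bF_d$ be the free group with generators $s_1,\dots,s_d$, and let $(\delta_w)$ be the canonical basis of $\ell^2(\bF_d)$. The \emph{master field} is the solution of \eqref{YM} on $\ell^2(\bF_d)$ such that
\be\label{Data}
u_\mu(0)\delta_w=\delta_{s_\mu w}\,,\qquad\eps_\mu(0)\delta_w=\pm\tfrac12\delta_w\,.
\ee
The sign is $+$ if the first letter of the reduced word $w$ is $s_\mu$, and $-$ otherwise. This solution exists for all $t$ (Proposition \ref{P-Master}). For any solution of \eqref{YM} and any loop $\gamma$, we write $u_\gamma:=u_{\mu_1}(t_1)\cdots u_{\mu_m}(t_m)$.

\begin{Thm}\label{T-Main}
Let $T>0$, and let $\gamma_1,\dots,\gamma_k$ be loops of length at most $m$, with times in $[-T,T]$.

\noindent(a) There exist numbers $c_0,c_1,\dots$, independent of $N$, such that, for all $J\ge1$ and $N\ge1$,
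\be\label{Exp}
\Big|\kappa_k(W_{\gamma_1},\dots,W_{\gamma_k})-\sum_{j=0}^{J-1}c_jN^{2-2k-2j}\Big|\le C_JN^{2-2k-2J}\,.
\ee
Moreover $|c_{J-1}|\le C_J$, and $C_J$ depends only on $J,k,m,d,\ba,\bb$ and $T$.

\noindent(b) If $k=1$, then $c_0=\la\delta_1,u_{\gamma_1}\delta_1\ra$, where $u$ is the master field. In particular $c_0$ does not depend on $L\ge1$.

\noindent(c) If the $\gamma_i$ are the projections of fixed loops in $\bZ^d$, then $\kappa_k(W_{\gamma_1},\dots,W_{\gamma_k})$ and each $c_j$ converge as $L\to\infty$, and the limits satisfy \eqref{Exp}.
\end{Thm}

By (a), products of Wilson loops factorize up to $O(N^{-2})$, and the fluctuations $N(W_\gamma-\la W_\gamma\ra)$ obey Wick's rule in the limit. Statement (b) contains the Eguchi--Kawai reduction. The limit is not trivial: for constant couplings and a plaquette at time $t$, equation \eqref{YM} gives $c_0=2abt^2+O(t^3)$. Since $a$ and $b$ may depend on time, the theorem also covers the states prepared from $\Omega$ by any protocol of finite duration, such as a slow passage from strong to weak coupling. More general initial states are considered in Proposition \ref{P-States}.

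Our second result has explicit constants. For a closed path $\gamma$ of length $|\gamma|$, set $W_\gamma(t):=\tr U_\gamma(t)$. Call two links adjacent if they lie on a common plaquette, and set $\omega:=4\sqrt{(d-1)\ba\bb}$.

\begin{Thm}\label{T-LR}
Let $\gamma,\gamma'$ be closed paths whose sets of links are at distance $r\ge0$ for this adjacency. For all $N,L\ge1$ and $s,t\in\bR$,
\be\label{LR}
\|[W_{\gamma'}(t),W_\gamma(s)]\|\le\frac{\ba|\gamma||\gamma'|}{N^2}\sum_{n\ge r}\frac{\omega^{2n}|t-s|^{2n+1}}{(2n+1)!}\,,
\ee
\be\label{Var}
\|(W_\gamma(t)-\la W_\gamma(t)\ra)\Omega\|\le\frac{|\gamma|}N\cosh(\omega t)\,.
\ee
\end{Thm}

The argument of Lieb and Robinson \cite{LR}, applied to \eqref{Ham}, gives a velocity of order $N^2$, which is the norm of a plaquette term. The velocity in \eqref{LR} is independent of $N$, and also of $\lambda$ when $a=1/b=\lambda$. Moreover, the commutator of two Wilson loops cannot be of order one before a time of order $\log N$. This is the time scale conjectured by Sekino and Susskind \cite{SS}; see \cite{LSHOH,LO} for bounds of this kind in models with bounded operators. By \eqref{Var}, factorization persists up to times of the same order.

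\smallskip
We stress what is not proved here. The lattice spacing is fixed, and the constants in \eqref{Exp} grow with $T$. We do not prove that ground states, Gibbs states or Euclidean measures have a large $N$ limit at weak coupling. In particular, statement (b) does not conflict with the failure of the Eguchi--Kawai reduction in equilibrium at weak coupling \cite{BHN}.

\subsection{Empirical Measures and Gauge Fields}

The empirical measure of $N$ classical particles is an exact solution of the Vlasov equation. The mean-field limit is therefore a consequence of the stability of that equation \cite{BraunHepp}. Golse and Paul \cite{GP} found a quantum counterpart of this fact. Their empirical measure is a linear map from one-particle observables to $N$-particle observables in the Heisenberg picture. It solves a closed equation, whose scalar solutions are the solutions of the Hartree equation. They then use stability estimates in operator norm, and the initial state enters only at the end.

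We follow the same strategy. The particle index is replaced by the color index, and the average over particles by $\tr$. For matrices $u_\mu$ and $\eps_\mu$, system \eqref{YM} is the classical Yang--Mills equation on a lattice with one site. We shall see that the quantum fields solve this same system exactly, for all $N$ and $L$. Thus the quantum theory and the master field are two solutions of one equation, and only their initial data differ.

Stability alone would give the limit, but not \eqref{Exp}. To obtain the expansion, we approximate the flow of \eqref{YM} by noncommutative polynomials, with an error smaller than every negative power of the degree. We then apply the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, which was developed for random unitary matrices in \cite{CGV,MdlS}.

\subsection{Outline of the paper}

The empirical measure is defined in section \ref{S-EM}, and its equation is derived in section \ref{S-Eq}. Theorem \ref{T-Main} is proved in section \ref{S-Main}, using three lemmas whose proofs occupy sections \ref{S-Approx} and \ref{S-Count} and Appendix \ref{A-Markov}. Theorem \ref{T-LR} is proved in section \ref{S-LR}.

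\section{A Quantum Empirical Measure for Gauge Fields}\label{S-EM}

\subsection{The electric field}

For every $N\times N$ matrix $A$, one has
\be\label{Magic}
\sum_\alpha T_\alpha AT_\alpha=(\Tr A)I\,,\qquad\sum_\alpha T_\alpha\Tr(T_\alpha A)=A\,.
\ee
Let $w$ be a word in the links and their inverses, and let $g_w$ be the corresponding product of matrices. An \emph{$e$-cut} of $w$ is a factorization $w=w'w''$ made either just before an occurrence of $e$, with sign $+$, or just after an occurrence of $e^{-1}$, with sign $-$. By the Leibniz rule,
\be\label{Cuts}
X_e^\alpha g_w=\sum_{e\text{-cuts}}\pm\,g_{w'}T_\alpha g_{w''}\,.
\ee

The electric field on the link $e$ is the operator on $\bC^N\otimes\fH_N$ given by
$$
E_e:=\frac1N\sum_\alpha T_\alpha\otimes X_e^\alpha-\frac12\,.
$$
Up to normalization, this is the matrix of Perelomov and Popov \cite{PP}, whose relation with free probability was found by Biane \cite{Biane}. It commutes with the Laplacian $\cK$, and is Hermitian on each of the finite-dimensional eigenspaces of $\cK$. Hence it is essentially self-adjoint on smooth functions.

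Let $\fP_j\subset\fH_N$ be the space of polynomials of degree at most $j$ in the entries of the matrices $g_e$ and their conjugates.

\begin{Lem}\label{L-E}
On smooth functions, and for each closed path $\gamma$, one has
\be\label{CommK}
[\tfrac12\cK,U_e]=E_eU_e\,,\qquad[\tfrac12\cK,U_e^*]=-U_e^*E_e\,,
\ee
\be\label{CommW}
[E_e,\tr U_\gamma]=\frac1{N^2}\sum_{e\text{-cuts of }\gamma}\pm\,U_{\gamma''\gamma'}\,.
\ee
Moreover $E_e$ preserves $\bC^N\otimes\fP_j$, and has norm at most $j+1$ on this space.
\end{Lem}

\begin{proof}
Since $[X_e^\alpha,U_e]=T_\alpha U_e$, one has $[(X_e^\alpha)^2,U_e]=2T_\alpha X_e^\alpha U_e-T_\alpha^2U_e$. Summing over $\alpha$, with $\sum T_\alpha^2=NI$, gives the first identity in \eqref{CommK}. The second one is its adjoint. Formula \eqref{CommW} follows from \eqref{Cuts} and the second identity in \eqref{Magic}.

Under left translations of $g_e$, the space $\fP_j$ is a quotient of a direct sum of tensor products of at most $j$ copies of $\bC^N$ or its dual. On the tensor product of $\bC^N$ with such a product, $\sum T_\alpha\otimes X_e^\alpha$ is a sum of at most $j$ terms. Up to sign, each term is either the flip $\sum T_\alpha\otimes T_\alpha$, or $\sum T_\alpha\otimes\overline{T_\alpha}$, which is $N$ times an orthogonal projection. The eigenvalues of the Hermitian operator $E_e+\frac12$ on $\bC^N\otimes\fP_j$ therefore lie in $[-j,j]$.
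\end{proof}

\subsection{Definition of the empirical measure}

As is customary for reduced models, we absorb the lattice into shift operators. On $\ell^2(\Lambda)\otimes\bC^N\otimes\fH_N$, set
$$
\bU_\mu:=\sum_{x\in\Lambda}|x\ra\la x+\hat\mu|\otimes U_{(x,\mu)}\,,\qquad\bE_\mu:=\sum_{x\in\Lambda}|x\ra\la x|\otimes E_{(x,\mu)}\,,
$$
and $\bU_{-\mu}:=\bU_\mu^*$. The $\bU_\mu$ are unitary and the $\bE_\mu$ are self-adjoint. Let $\cA$ be the algebra of noncommutative polynomials in the letters $u_{\pm\mu}$ and $\eps_\mu$, for $1\le\mu\le d$.

\begin{Def}
For $x\in\Lambda$ and $t\in\bR$, the quantum empirical measure is the linear map which sends $P\in\cA$ to the operator
$$
\cM_N^x(t)P:=\tr\,\la x|P(\bU(t),\bE(t))|x\ra\,,
$$
acting on the smooth functions in $\fH_N$. We write $\cM_N^x:=\cM_N^x(0)$, and use the same notation for words in the letters $u_{\pm\mu}$ and $e^{i\sigma\eps_\mu}$, with $\sigma\in\bR$.
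\end{Def}

Multiplying the shift operators shows that, for a loop $\gamma$ based at $x$,
\be\label{WU}
W_\gamma=\tr\,\la x|\bU_{\mu_1}(t_1)\cdots\bU_{\mu_m}(t_m)|x\ra\,.
\ee

\section{An Evolution Equation for $\cM_N^x(t)$}\label{S-Eq}

\subsection{Solutions with unbounded electric field}

Since $\bE_\mu$ is unbounded, we write \eqref{YM} in the interaction picture. Set $\theta(t):=\int_0^ta(s)\dd s$. All Hilbert spaces are separable, and integrals of operators are taken in the strong sense.

\begin{Def}\label{D-Sol}
Let $\eps_1^0,\dots,\eps_d^0$ be self-adjoint operators. A strongly continuous family of unitary operators $u_\mu(t)$ is a solution of \eqref{YM}, with initial electric field $\eps^0$, if
$$
v_\mu(t):=e^{-i\theta(t)\eps_\mu^0}u_\mu(t)\quad\text{and}\quad\eta_\mu(t):=i\int_0^tb(s)F_\mu(u(s))\dd s
$$
satisfy
\be\label{Mild}
v_\mu(t)=u_\mu(0)+i\int_0^ta(s)e^{-i\theta(s)\eps_\mu^0}\eta_\mu(s)e^{i\theta(s)\eps_\mu^0}v_\mu(s)\dd s\,.
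\ee
\end{Def}

If $\eps^0$ is bounded, this is equivalent to \eqref{YM}, with $\eps_\mu(t)=\eps_\mu^0+\eta_\mu(t)$.

\subsection{The equation}

Let $\cD_t$ be the derivation of $\cA$ such that
$$
\cD_tu_\mu=ia(t)\eps_\mu u_\mu\,,\quad\cD_tu_{-\mu}=-ia(t)u_{-\mu}\eps_\mu\,,\quad\cD_t\eps_\mu=ib(t)F_\mu(u)\,.
$$

\begin{Thm}\label{T-Eq}
For all $N,L\ge1$, the family $\bU(t)$ is a solution of \eqref{YM} with initial electric field $\bE$. On smooth functions,
\be\label{EqM}
\partial_t\cM_N^x(t)=\cM_N^x(t)\circ\cD_t\,.
\ee
\end{Thm}

\begin{proof}
Multiplication by $\Phi$ is bounded on every Sobolev space of $U(N)^\cE$, and the $e^{i\theta\cK}$ form a unitary group on each of them. The Dyson series for $e^{i\theta(t)\cK/2}S(t)$ therefore converges in all these spaces. Hence $S(t)$ and $S(t)^*$ preserve smooth functions, and we may differentiate in $t$ on such functions.

Let $e=(x,\mu)$. The positive $e$-cuts of the plaquettes in $\Phi$ produce the words $p(x,\mu,\nu)$ with $|\nu|\ne\mu$, each of them once. The negative cuts produce their inverses. Since $[\Phi,U_e]=0$ and $[\cK,E_e]=0$, Lemma \ref{L-E} gives
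\be\label{Heis}
\begin{aligned}
\partial_tU_e(t)&=iaE_e(t)U_e(t)\,,\qquad\partial_tU_e(t)^*=-iaU_e(t)^*E_e(t)\,,\\
\partial_tE_e(t)&=ib\sum_{|\nu|\ne\mu}\big(U_{p(x,\mu,\nu)}(t)-U_{p(x,\mu,\nu)}(t)^*\big)\,.
\end{aligned}
\ee
On the other hand, $\bU_\mu\bU_\nu\bU_{-\mu}\bU_{-\nu}=\sum_x|x\ra\la x|\otimes U_{p(x,\mu,\nu)}$. Hence $(\bU(t),\bE(t))$ satisfies \eqref{YM} on smooth functions, and \eqref{EqM} follows by the Leibniz rule. Differentiating $e^{-i\theta(t)\bE_\mu}\bU_\mu(t)$ gives \eqref{Mild} on smooth functions. All operators in \eqref{Mild} are bounded, so this identity extends by density.
\end{proof}

No ordering correction appears in \eqref{Heis}: the only one has been absorbed by the constant $-\frac12$ in $E_e$.

\subsection{The master field is a special case of equation \eqref{EqM}}

\begin{Prop}\label{P-Master}
The Cauchy problem \eqref{YM}--\eqref{Data} has a unique global solution. The scalar-valued map $P\mapsto\la\delta_1,P(u(t),\eps(t))\delta_1\ra I$ solves \eqref{EqM}.
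\end{Prop}

\begin{proof}
The operator $iF_\mu(u)$ is self-adjoint for all bounded $u_1,\dots,u_d$. Thus \eqref{YM} is a locally Lipschitz differential equation for bounded $u_\mu$ and bounded self-adjoint $\eps_\mu$. The first equation keeps $u_\mu$ unitary. Then $\|F_\mu(u)\|\le4(d-1)$, so that $\|\eps_\mu(t)\|$ grows at most linearly, and the solution is global. The last statement is again the Leibniz rule.
\end{proof}

\section{The 't Hooft Expansion: Proof of Theorem \ref{T-Main}}\label{S-Main}

In this section and the next one, constants depend only on $k,m,d,\ba,\bb$ and $T$. The value of $C$ may change from line to line. The base point of $\gamma_i$ is $x_i$.

\smallskip
\noindent\textit{Step 1.} We first express the Wilson loops in terms of the initial fields.

Consider the words of length at most $D$ in the letters $u_{\pm\mu}$ and $e^{i\sigma\eps_\mu}$, where $|\sigma|\le\ba T$. They form a finite union of cubes. An \emph{expression of size $D$} is a complex Borel measure $Q$ on this set, with total variation at most $e^D$. Given unitary operators $u_\mu$ and self-adjoint operators $\eps_\mu$, its value is the bounded operator
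$$
Q(u,\eps):=\int w(u,\eps)\,Q(\mathrm dw)\,.
$$

\begin{Lem}\label{L-Approx}
There is an integer $C_0$ with the following property. For each loop $\gamma$ as in Theorem \ref{T-Main} and each $n\ge0$, there is an expression $Q_n$ of size $D_n:=C_05^n$ such that every solution of \eqref{YM}, on any Hilbert space, satisfies
$$
\|u_\gamma-Q_n(u(0),\eps^0)\|\le C^{n+1}/n!\,.
$$
The expression $Q_n$ depends only on $n,a,b,T$ and on the directions and times of $\gamma$.
\end{Lem}

The proof is postponed to section \ref{S-Approx}. Let $Q_{i,n}$ be the expression associated with $\gamma_i$. By Theorem \ref{T-Eq} and \eqref{WU}, for all $N$ and $L$,
\be\label{WQ}
\|W_{\gamma_i}-\cM_N^{x_i}Q_{i,n}\|\le C^{n+1}/n!\,.
\ee

\smallskip
\noindent\textit{Step 2.} Next we replace these expressions by polynomials. Let $M_n:=C_1D_n$. Since $M!\ge(M/e)^M$, we can choose the integer $C_1$ so large that
$$
\rho_n:=\frac{(\ba T(kD_n+1))^{M_n}}{M_n!}\le e^{-3kD_n}\qquad\text{for all }n\,.
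$$
In $Q_{i,n}$, replace each letter $e^{i\sigma\eps_\mu}$ by $\sum_{l<M_n}(i\sigma\eps_\mu)^l/l!$, and integrate. We obtain a polynomial $P_{i,n}\in\cA$ of degree at most $D_nM_n$.

Let $I\subset\{1,\dots,k\}$, choose a word in $Q_{i,n}$ for each $i\in I$, and apply the ordered product of their images under $\cM_N^{x_i}$ to $\Omega$. At most $kD_n$ letters occur. Each $\bU_{\pm\mu}$ raises the polynomial degree in $g$ by at most one, and functions of $\bE_\mu$ do not raise it. Hence all the intermediate vectors have components in $\fP_{kD_n}$, both before and after the replacement. On such vectors $\|\bE_\mu\|\le kD_n+1$, by Lemma \ref{L-E}. Each replacement therefore changes a unitary factor by at most $\rho_n$ in norm. Integrating over the words, we find
\be\label{Taylor}
\Big|\Big\la\prod_{i\in I}\cM_N^{x_i}P_{i,n}\Big\ra-\Big\la\prod_{i\in I}\cM_N^{x_i}Q_{i,n}\Big\ra\Big|\le e^{kD_n}\big((1+\rho_n)^{kD_n}-1\big)\le e^{-kD_n}\,.
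\ee

Set $\kappa^{(n)}(N):=\kappa_k(\cM_N^{x_1}P_{1,n},\dots,\cM_N^{x_k}P_{k,n})$. The function $\kappa_k$ is a fixed polynomial in these ordered moments, and $\|W_{\gamma_i}\|\le1$. Thus \eqref{WQ} and \eqref{Taylor} imply that
$$
|\kappa_k(W_{\gamma_1},\dots,W_{\gamma_k})-\kappa^{(n)}(N)|\le C^{n+1}/n!\,.
$$
With $\kappa^{(-1)}:=0$ and $\Delta_n:=\kappa^{(n)}-\kappa^{(n-1)}$, we arrive at
\be\label{Telescope}
\kappa_k(W_{\gamma_1},\dots,W_{\gamma_k})=\sum_{n\ge0}\Delta_n(N)\,,\qquad|\Delta_n(N)|\le C^{n+1}/n!\,,
\ee
for all $N\ge1$.

\smallskip
\noindent\textit{Step 3.} We now study the dependence of $\Delta_n$ on $N$. For an integer $D\ge1$, let $\cR_D$ be the vector space of rational functions
$$
r(h)=\frac{p(h)}{q_D(h)}\,,\qquad\deg p\le3D^2\,,\qquad q_D(h):=\prod_{j=1}^D(1-j^2h)^D\,.
$$
We denote by $r_j$ the Taylor coefficients of $r$ at $h=0$.

\begin{Lem}\label{L-Count}
Let $P_1,\dots,P_k\in\cA$ satisfy $\sum\deg P_i\le D$. There exists $r\in\cR_D$ such that $r_j=0$ for $j<k-1$, and
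$$
\kappa_k(\cM_N^{x_1}P_1,\dots,\cM_N^{x_k}P_k)=r(N^{-2})\qquad\text{for all }N>D\,.
$$
If $k=1$, then $r_0=\la\delta_1,P_1(u(0),\eps(0))\delta_1\ra$, with the data \eqref{Data}.
\end{Lem}

\begin{Lem}\label{L-Markov}
Let $|\Delta(N)|\le\epsilon$ for all $N\ge1$, and assume that $\Delta(N)=r(N^{-2})$ for all $N>D$, with $r\in\cR_D$. Then, for all $l\ge0$ and $N\ge1$,
$$
|r_l|\le11\epsilon(3D)^{12l}\,,\qquad\Big|\Delta(N)-\sum_{j<l}r_jN^{-2j}\Big|\le23\epsilon(3D)^{12l}N^{-2l}\,.
$$
\end{Lem}

These lemmas are proved in section \ref{S-Count} and in Appendix \ref{A-Markov}. They apply to $\Delta_n$, with $D=kD_nM_n\le C25^n$ and $\epsilon=C^{n+1}/n!$. Call $r_{n,j}$ the resulting coefficients. For each $l$, one has
\be\label{Summable}
\sum_{n\ge0}\frac{C^{n+1}}{n!}(3C25^n)^{12l}<\infty\,.
\ee
Hence the series $c_j:=\sum_nr_{n,k-1+j}$ converges absolutely. Apply Lemma \ref{L-Markov} with $l=k-1+J$, and sum over $n$. In view of \eqref{Telescope}, this proves (a).

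\smallskip
\noindent\textit{Step 4.} Let $k=1$. By Lemma \ref{L-Count},
$$
c_0=\lim_{n\to\infty}\la\delta_1,P_{1,n}(u(0),\eps(0))\delta_1\ra\,.
$$
Since $\|\eps_\mu(0)\|=\frac12$, the estimate leading to \eqref{Taylor} allows us to replace $P_{1,n}$ by $Q_{1,n}$ in this limit. Lemma \ref{L-Approx}, applied to the master field, then gives (b).

\smallskip
\noindent\textit{Step 5.} The polynomials $P_{i,n}$ do not depend on $L$. For fixed $n$, the function $\Delta_n$ involves only the links within a fixed distance of $x_1,\dots,x_k$. In the setting of (c), it is therefore independent of $L$ when $L$ is large, and so are the $r_{n,j}$. The bounds \eqref{Telescope} and \eqref{Summable} are uniform in $L$, and (c) follows by dominated convergence.\qed

\smallskip
Step 1 does not involve the initial state. It shows that factorization is propagated from any initial state in which it holds. For a density operator $R$, denote by $\|A\|_R$ the Hilbert--Schmidt norm of $AR^{1/2}$.

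\begin{Prop}\label{P-States}
Fix $L$ and $x$, and let $R_N$ be density operators on $\fH_N$. Assume that, for each word $w$ in the letters $u_{\pm\mu}$ and $e^{i\sigma\eps_\mu}$, there is a number $\varphi(w)$ such that $\|\cM_N^xw-\varphi(w)\|_{R_N}\to0$. Then, for each loop $\gamma$ based at $x$, there is a number $\varphi_\gamma$ such that $\|W_\gamma-\varphi_\gamma\|_{R_N}\to0$.

If $\varphi(w)=\la\xi,w(u(0),\eps^0)\xi\ra$ for some solution of \eqref{YM} and some unit vector $\xi$, then $\varphi_\gamma=\la\xi,u_\gamma\xi\ra$.
\end{Prop}

\begin{proof}
The function $\varphi$ is a pointwise limit of continuous functions bounded by $1$. Set $\varphi_n:=\int\varphi\dd Q_n$. By dominated convergence, $\|\cM_N^xQ_n-\varphi_n\|_{R_N}\to0$. Thus \eqref{WQ} gives $\limsup_N\|W_\gamma-\varphi_n\|_{R_N}\le C^{n+1}/n!$. Hence $(\varphi_n)$ is a Cauchy sequence, and its limit is the desired $\varphi_\gamma$. The last statement follows from Lemma \ref{L-Approx}.
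\end{proof}

\section{Proof of Lemma \ref{L-Approx}}\label{S-Approx}

We treat nonnegative times; negative times are handled in the same way. With the notation of Definition \ref{D-Sol}, set $y:=(v_\mu,\eta_\mu)_{1\le\mu\le d}$, and let $\|y\|$ be the maximum of the norms of its components. Then
$$
y(t)=y(0)+\int_0^tG(s,y(s))\dd s\,,\qquad y(0)=(u_\mu(0),0)_\mu\,,
$$
where the components of $G(s,y)$ are
$$
ia(s)e^{-i\theta(s)\eps_\mu^0}\eta_\mu e^{i\theta(s)\eps_\mu^0}v_\mu\qquad\text{and}\qquad ib(s)F_\mu\big((e^{i\theta(s)\eps_\nu^0}v_\nu)_{1\le\nu\le d}\big)\,.
$$
Since $v_\mu(t)$ is unitary, one has $\|y(t)\|\le R-1$ on $[0,T]$, with $R:=2+4(d-1)\bb T$. There is a constant $\Gamma\ge1$ such that $G(s,\cdot)$ is bounded by $\Gamma$ and $\Gamma$-Lipschitz on the ball $\|y\|\le R$. This constant is the same for all solutions, because $\eps^0$ enters $G$ only through unitary factors.

\subsection{A first approximation}

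The field $G$ is not globally Lipschitz, so the Picard iteration must be started close to the solution. For this we use the Euler scheme. Let $K$ be the smallest integer such that $\delta:=T/K$ satisfies $\Gamma\delta\le e^{-2\Gamma T}$. Set $y^0(0):=y(0)$ and
$$
y^0(t):=y^0(j\delta)+\int_{j\delta}^tG(s,y^0(j\delta))\dd s\,,\qquad j\delta\le t\le(j+1)\delta\,.
$$
Let $\zeta_j:=\|y^0(j\delta)-y(j\delta)\|+\Gamma\delta$. If $\zeta_j\le1$, then $\|G(s,y^0(j\delta))-G(s,y(s))\|\le\Gamma\zeta_j$ on the $j$-th interval. On this interval, one therefore has
$$
\|y^0(t)-y(t)\|+\Gamma\delta\le(1+\Gamma\delta)\zeta_j\,.
$$
Since $\zeta_0=\Gamma\delta$, induction on $j$ gives $\|y^0(t)-y(t)\|\le\Gamma\delta e^{\Gamma T}\le e^{-\Gamma T}$ on $[0,T]$.

\subsection{Iteration}

Set $y^{n+1}(t):=y(0)+\int_0^tG(s,y^n(s))\dd s$. We claim that
\be\label{Picard}
\|y^n(t)-y(t)\|\le e^{-\Gamma T}\frac{(\Gamma t)^n}{n!}\le1\,,\qquad0\le t\le T\,.
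\ee
This holds for $n=0$. If it holds for $n$, then $\|y^n(s)\|\le R$, and the Lipschitz bound gives it for $n+1$.

\subsection{Conclusion}

By construction, the components of $y^n(t)$ are finite sums of iterated time integrals of words, with scalar coefficients that do not depend on the solution. Hence they are values at $(u(0),\eps^0)$ of expressions in the sense of section \ref{S-Main}.

We estimate their size. Taking adjoints preserves the size, and sizes add under products. Each monomial of $G$ has at most four factors from $y$ or $y^*$, and at most four exponentials. Starting from expressions of size $D\ge1$, one step of either scheme thus produces words of length at most $4D+4$, with total variation at most
$$
e^D+T\big(\ba+4(d-1)\bb\big)e^{4D}\,.
$$
The new size is at most $5D$ as soon as $D$ exceeds a suitable integer $D_*$. Hence $y^n(t)$ has size $5^{K+n}D_*$.

Finally, let $Q_n$ be obtained from $u_\gamma$ by replacing each $u_\mu(t_j)$ with $e^{i\theta(t_j)\eps_\mu^0}v_\mu^n(t_j)$, and each $u_{-\mu}(t_j)$ with the adjoint of this expression. The size of $Q_n$ is at most $m(5^{K+n}D_*+1)$. By \eqref{Picard}, the error is at most $2^m(\Gamma T)^n/n!$.\qed

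\section{Proof of Lemma \ref{L-Count}}\label{S-Count}

In this section $h:=N^{-2}$. The symbol $O(\cdot)$ refers to $N\to\infty$, all other data being fixed. On multiplication operators, $\la\cdot\ra$ is the Haar integral and $\kappa_j$ is the usual joint cumulant.

\subsection{Trace polynomials}

We use the calculus of trace polynomials, as in \cite{Cebron,DHK}. Let $\bF$ be the free group generated by $\cE$. Let $\cT$ be the algebra of polynomials in commuting variables $\tau_w$, one for each nontrivial conjugacy class of $\bF$, and set $\tau_1:=1$. The length of a monomial is the sum of the lengths of the cyclically reduced words in it. Let $\cT_D$ be the span of the monomials of length at most $D$, and $\cT_D^+$ the span of those that are not constant.

For each $N$, the substitutions $\tau_w\mapsto\tr g_w$ and $w\mapsto g_w$ turn elements of $\cT$ into functions, and elements of $\cT\otimes\bC[\bF]$ into matrix-valued functions. The trace of the latter is represented by the $\cT$-linear map $\tau:w\mapsto\tau_w$.

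Define a derivation $\partial_e:\cT\to\cT\otimes\bC[\bF]$ by $\partial_e\tau_w:=\sum_{e\text{-cuts}}\pm w''w'$, for cyclically reduced $w$. By \eqref{Cuts}, one has $X_e^\alpha f=\tr(T_\alpha\partial_ef)$. Let $E_e$ act on matrix-valued functions column by column. By \eqref{Magic}, for $f\in\cT$ and reduced $w$,
\be\label{ActE}
E_e(fw)=f\Big(\sum_{e\text{-cuts}}\pm\,\tau_{w'}w''-\tfrac12w\Big)+h(\partial_ef)w\,.
\ee
We regard \eqref{ActE} as the definition of an operator on $\cT[h]\otimes\bC[\bF]$. It does not increase the total length. The operator $U_e$ is represented by left multiplication by $e$.

If $P$ is a word of $\cA$, then $\la x|P(\bU,\bE)|x\ra$ is either zero or a word in the $U_e^{\pm1}$ and $E_e$. Hence $\cM_N^xP$ is represented by an operator on $\cT[h]$, independent of $N$: apply this word to $f\otimes1$, and then apply $\tau$.

\subsection{Haar integrals}

The next lemma is essentially known (see \cite{CS,CMSS}). We include a proof in the form needed here.

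\begin{Lem}\label{L-Haar}
(a) Let $f\in\cT_D$. For $N>D$ one has $\la f\ra=c(h)$, where $c$ is a rational function such that $q_Dc$ is a polynomial of degree at most $D^2+D$. The number $c(0)$ is the constant term of $f$.

\noindent(b) For all $f_1,\dots,f_j\in\cT$, one has $\kappa_j(f_1,\dots,f_j)=O(h^{j-1})$.
\end{Lem}

\begin{proof}
Let $w$ be cyclically reduced, of length $n\ge1$. By \eqref{Magic} and \eqref{Cuts},
\be\label{Split}
\cK\tau_w=n\tau_w+2\sum\pm\,\tau_{w_1}\tau_{w_2}\,.
\ee
The sum is over the pairs of cuts associated with the same link, and $w_1,w_2$ are the two arcs of the cyclic word between these cuts. Both arcs are nonempty reduced words, so that $w_1\ne1$ and $w_2\ne1$. Next, set $\cB(f,f'):=\sum_e\tau(\partial_ef\,\partial_ef')$. Then $\frac1N\sum_{e,\alpha}X_e^\alpha f\,X_e^\alpha f'=h\cB(f,f')$, and therefore
\be\label{IPP}
\cK(ff')=f\cK f'+f'\cK f+2h\cB(f,f')\,,\qquad\la(\cK f)f'\ra=-h\la\cB(f,f')\ra\,.
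\ee

It follows that $\cK$ is represented on the finite-dimensional space $\cT_D$ by $\cK_0+h\cK_1$. Here $\cK_0$ is the derivation defined by \eqref{Split}, and $\cK_1$ does not depend on $N$. The operator $\cK_0$ preserves $\cT_D^+$. If the monomials are ordered by their number of factors, it is triangular, and its diagonal entries are the lengths. Hence it is invertible on $\cT_D^+$. For small $h$, we can thus write
\be\label{Poisson}
f=c(h)+(\cK_0+h\cK_1)\chi(h)\,,\qquad c(h)\in\bC\,,\quad\chi(h)\in\cT_D^+\,,
\ee
where $c$ and $\chi$ are rational and regular at $0$, and $c(0)$ is the constant term of $f$. Integrating, we get $\la f\ra=c(N^{-2})$ for large $N$.

To locate the poles of $c$, we use the Weingarten formula \cite{CS}. A monomial in the entries of a Haar unitary matrix and their conjugates has integral zero, unless it has the same degree $n$ in both. In that case, for $N\ge n$, its integral is
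$$
\sum_{\sigma,\pi\in\mathfrak S_n}\delta_\sigma\delta'_\pi\,\frac1{n!}\sum_{Y\vdash n}\frac{\chi^Y(\mathrm{id})\chi^Y(\pi\sigma^{-1})}{\prod_{(i,j)\in Y}(N+j-i)}\,.
$$
Here $\chi^Y$ is the character of $\mathfrak S_n$ with Young diagram $Y$. The factor $\delta_\sigma$ is $1$ if $\sigma$ matches the row indices of the entries with those of the conjugate entries, and $0$ otherwise; $\delta'_\pi$ is the same for column indices. Summing over the indices gives nonnegative powers of $N$, and the normalization of the traces gives at most $D$ factors $1/N$.

Hence, for $N>D$, the integral $\la f\ra$ is a rational function of $N$ whose poles are integers in $[-D,D]$. Their order is at most $D$, except at $0$, where it is at most $2D$. This function coincides with $c(N^{-2})$. So the poles of $c$ are among the points $1/j^2$ with $1\le j\le D$, they have order at most $D$, and $c$ grows at most like $|h|^D$ at infinity. This proves (a).

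We prove (b) by induction, the case $j=1$ being clear. Apply \eqref{Poisson} to $f_1$; the constant $c(h)$ does not contribute to cumulants of order $j\ge2$. Use the second identity in \eqref{IPP} with $f=\chi$ and $f'=\exp(\sum_{i\ge2}z_if_i)$, and divide by $\la f'\ra$. The coefficient of $z_2\cdots z_j$ gives
$$
\kappa_j(f_1,\dots,f_j)=-h\sum_{i=2}^j\kappa_{j-1}\big(\cB(\chi,f_i),f_2,\dots,f_{i-1},f_{i+1},\dots,f_j\big)\,.
$$
Since $\chi(h)$ remains bounded in a finite-dimensional space, (b) follows.
\end{proof}

\subsection{Conclusion}

By multilinearity, we may assume that $P_i$ is a word of length $l_i$, with $\sum l_i\le D$. Let $A_i$ be the operator on $\cT[h]$ which represents $\cM_N^{x_i}P_i$.

\smallskip
\noindent\textit{Rationality.} Let $I\subset\{1,\dots,k\}$ and $l:=\sum_{i\in I}l_i$. Then $(\prod_{i\in I}A_i)1$ is a polynomial in $h$ of degree at most $l$, with coefficients in $\cT_l$. By Lemma \ref{L-Haar}(a), its integral is of the form $p/q_l$ with $\deg p\le l^2+2l$, where $q_0:=1$. The function $\kappa_k$ is a linear combination of products of such moments over the partitions of $\{1,\dots,k\}$. Since $q_lq_{l'}$ divides $q_{l+l'}$, it has the form $p/q_D$ with $\deg p\le D^2+2D$. It is therefore given by some $r\in\cR_D$.

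\smallskip
\noindent\textit{Order of vanishing.} Let $z_1,\dots,z_k$ be commuting variables with $z_i^2=0$. Let $\Sigma$ be a polynomial in $z$ with coefficients in $\cT[h]$, vanishing at $z=0$. Then $e^{\Sigma/h}$ is a finite sum, and \eqref{ActE} shows that
$$
e^{-\Sigma/h}E_ee^{\Sigma/h}=E_e+\partial_e\Sigma\,.
$$
The right hand side contains no negative power of $h$. Multiplication by $e^{\Sigma/h}$ commutes with $U_e^{\pm1}$ and with $\tau$. Hence $\Sigma_i:=e^{-\Sigma/h}A_i(e^{\Sigma/h})$ also has coefficients in $\cT[h]$, and
$$
(1+z_iA_i/h)e^{\Sigma/h}=e^{(\Sigma+z_i\Sigma_i)/h}\,.
$$
By induction, $(1+z_1A_1/h)\cdots(1+z_kA_k/h)1=e^{\Sigma/h}$ for some $\Sigma$ of the same type. Thus $h^{-k}r(h)$ is the coefficient of $z_1\cdots z_k$ in
$$
\log\la e^{\Sigma/h}\ra=\sum_{j=1}^k\frac{h^{-j}}{j!}\kappa_j(\Sigma,\dots,\Sigma)\,.
$$
By Lemma \ref{L-Haar}(b), this coefficient is $O(h^{-1})$. Therefore $r(h)=O(h^{k-1})$.

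\smallskip
\noindent\textit{The leading term for $k=1$.} By Lemma \ref{L-Haar}(a), $r_0$ is obtained from $A_11$ by setting $h=0$ and $\tau_w=0$ for all $w\ne1$. The submodule of $\cT[h]\otimes\bC[\bF]$ generated by $h$ and these $\tau_w$ is preserved by \eqref{ActE}, so we may compute in the quotient $\bC[\bF]$. There, only a cut with empty $w'$ contributes. Hence $E_ew=\frac12w$ if the reduced word $w$ begins with the letter $e$, and $E_ew=-\frac12w$ otherwise. The map $\tau$ becomes the coefficient of the empty word.

Now let $\bU_{\pm\mu}$ and $\bE_\mu$ act on $\ell^2(\Lambda)\otimes\bC[\bF]$ by these rules, starting from $|x_1\ra\otimes1$. They preserve the span of the vectors $|x\ra\otimes w$, where $w$ is a reduced path from $x$ to $x_1$. Recording the directions of the steps is a bijection from the set of these paths onto $\bF_d$. This bijection maps the empty path to $1$, and transforms $\bU_\mu$ and $\bE_\mu$ into the operators \eqref{Data}. Hence $r_0=\la\delta_1,P_1(u(0),\eps(0))\delta_1\ra$.\qed

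\section{Proof of Theorem \ref{T-LR}}\label{S-LR}

As in \cite{GP}, the point is to propagate the smallness of a commutator. Fix $s$, let $\phi:=W_\gamma(s)$, and set
$$
\alpha_e(t):=\|[U_e(t),\phi]\|=\|[U_e(t)^*,\phi]\|\,,\qquad\beta_e(t):=\|[E_e(t),\phi]\|\,.
$$
One has $\alpha_e(s)=0$, and $\sum_e\beta_e(s)\le|\gamma|/N^2$ by \eqref{CommW}. The last equation in \eqref{Heis} shows that $\beta_e$ is finite and continuous. We take $t\ge s$; the case $t\le s$ is identical.

\smallskip
\noindent\textit{Step 1.} By \eqref{Heis},
$$
\partial_t\big(U_e(t)^*\phi U_e(t)\big)=-iaU_e(t)^*[E_e(t),\phi]U_e(t)\,.
$$
Since $\alpha_e(t)=\|U_e(t)^*\phi U_e(t)-\phi\|$, we get
\be\label{Alpha}
\alpha_e(t)\le\ba\int_s^t\beta_e(t')\dd t'\,.
\ee
Let $n_p(e)$ be the number of sides of the plaquette $p$ equal to $e^{\pm1}$, and set
$$
\mathsf A_{ee'}:=\frac1{8(d-1)}\sum_{x\in\Lambda}\sum_{1\le\mu<\nu\le d}n_{p(x,\mu,\nu)}(e)\,n_{p(x,\mu,\nu)}(e')\,.
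$$
This matrix is symmetric, its entries are nonnegative, and its rows have sum $1$. It is therefore a contraction on $\ell^1(\cE)$. Taking the commutator of the last equation in \eqref{Heis} with $\phi$ gives, componentwise,
$$
\beta(t)\le\beta(s)+16(d-1)\bb\int_s^t\mathsf A\alpha(t')\dd t'\le\beta(s)+\omega^2\int_s^t(t-t')\mathsf A\beta(t')\dd t'\,.
$$
Iterating this inequality, we obtain
\be\label{Beta}
\beta(t)\le\sum_{n\ge0}\frac{(\omega|t-s|)^{2n}}{(2n)!}\mathsf A^n\beta(s)\,.
\ee

For each link $e$ of $\gamma'$, the number $(\mathsf A^n\beta(s))_e$ is at most $|\gamma|/N^2$, and vanishes if $n<r$. Besides, $\|[W_{\gamma'}(t),\phi]\|$ is at most the sum of the $\alpha_e(t)$ over the steps of $\gamma'$. Thus \eqref{LR} follows from \eqref{Alpha} and \eqref{Beta}.

\smallskip
\noindent\textit{Step 2.} The eigenvalues of $\sum_\alpha(X_e^\alpha)^2$ are the Casimir values
$$
\sum_il_i^2+\sum_{i<j}(l_i-l_j)\,,\qquad l_1\ge\dots\ge l_N\,,\quad l_i\in\bZ\,.
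$$
They are at least $N$ unless all the $l_i$ vanish. Hence $\cK\ge1$ on $\Omega^\perp$. On the other hand, $\cK=N^2\sum_e\tr\big((E_e+\frac12)^2\big)$, and $E_e+\frac12$ vanishes on $\bC^N\otimes\Omega$. If $(\xi_j)$ is an orthonormal basis of $\bC^N$, then
$$
\|(\phi-\la\phi\ra)\Omega\|^2\le\la\phi\Omega,\cK\phi\Omega\ra=N\sum_{e,j}\|[E_e,\phi](\xi_j\otimes\Omega)\|^2\le N^2\sum_e\beta_e(0)^2\,.
$$
By \eqref{Beta} at $t=0$, one has $\sum_e\beta_e(0)\le|\gamma|N^{-2}\cosh(\omega s)$. This proves \eqref{Var}.\qed

\begin{appendix}

\section{The Markov Inequality and the Proof of Lemma \ref{L-Markov}}\label{A-Markov}

The argument below is that of \cite{CGTV}, adapted to $\cR_D$. The inequality of A. Markov \cite{BE} states that a polynomial $p$ of degree at most $n$ satisfies
$$
\|p'\|\le2n^2\delta^{-1}\|p\|\,,
$$
where $\|\cdot\|$ is the sup norm on $[0,\delta]$. The complex case follows from the real one by considering $\Re(e^{i\vartheta}p)$.

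Write $r=p/q_D$, and set $n:=3D^2$, $N_0:=4n^2$ and $\delta:=N_0^{-2}$. For $N\ge N_0$ one has $0<q_D(N^{-2})\le1$, so that $|p(N^{-2})|\le\epsilon$. Each point of $[0,\delta]$ is within $N_0^{-3}$ of one of these points $N^{-2}$. Hence
$$
\|p\|\le\epsilon+N_0^{-3}\|p'\|\le\epsilon+\tfrac12\|p\|\,,
$$
and $\|p\|\le2\epsilon$. Iterating Markov's inequality gives $|p^{(j)}(0)|\le2\epsilon(2n^2/\delta)^j$. Therefore $|p|\le2e\epsilon$ on the complex disk of radius $\rho:=\delta/(2n^2)=1/(32n^6)$ centered at $0$. On this disk, $|q_D|\ge1-D^4\rho\ge\frac12$, and so $|r|\le11\epsilon$.

Set $B:=(3D)^{12}$. Since $\rho\ge2/B$, Cauchy's estimate gives $|r_j|\le11\epsilon(B/2)^j$. Let $y:=BN^{-2}$. If $y\le1$, then $N>D$, and the remainder to be estimated is at most
$$
11\epsilon\sum_{j\ge l}(y/2)^j\le22\epsilon y^l\,.
$$
If $y>1$, it is at most $\epsilon+11\epsilon\sum_{j<l}(y/2)^j\le23\epsilon y^l$.\qed

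\end{appendix}

\begin{thebibliography}{99}

\bibitem{AV}
I.Ya. Aref'eva, I.V. Volovich:
\textit{The master field for QCD and $q$-deformed quantum field theory},
arXiv:hep-th/9510210.

\bibitem{BHN}
G. Bhanot, U.M. Heller, H. Neuberger:
\textit{The quenched Eguchi--Kawai model},
Phys. Lett. B \textbf{113} (1982), 47--50.

\bibitem{Biane}
P. Biane:
\textit{Representations of unitary groups and free convolution},
Publ. Res. Inst. Math. Sci. \textbf{31} (1995), 63--79.

\bibitem{BE}
P. Borwein, T. Erd\'elyi:
``Polynomials and Polynomial Inequalities'',
Springer, New York, 1995.

\bibitem{BraunHepp}
W. Braun, K. Hepp:
\textit{The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles},
Commun. Math. Phys. \textbf{56} (1977), 101--113.

\bibitem{Cebron}
G. C\'ebron:
\textit{Free convolution operators and free Hall transform},
J. Funct. Anal. \textbf{265} (2013), 2645--2708.

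\bibitem{Chatterjee}
S. Chatterjee:
\textit{Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit},
Commun. Math. Phys. \textbf{366} (2019), 203--268.

\bibitem{CJ}
S. Chatterjee, J. Jafarov:
\textit{The $1/N$ expansion for $SO(N)$ lattice gauge theory at strong coupling},
arXiv:1604.04777.

\bibitem{CGTV}
C.-F. Chen, J. Garza-Vargas, J.A. Tropp, R. van Handel:
\textit{A new approach to strong convergence},
arXiv:2405.16026.

\bibitem{CGV}
C.-F. Chen, J. Garza-Vargas, R. van Handel:
\textit{A new approach to strong convergence II. The classical ensembles},
arXiv:2412.00593.

\bibitem{CMSS}
B. Collins, J.A. Mingo, P. \'Sniady, R. Speicher:
\textit{Second order freeness and fluctuations of random matrices III. Higher order freeness and free cumulants},
Doc. Math. \textbf{12} (2007), 1--70.

\bibitem{CS}
B. Collins, P. \'Sniady:
\textit{Integration with respect to the Haar measure on unitary, orthogonal and symplectic group},
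Commun. Math. Phys. \textbf{264} (2006), 773--795.

\bibitem{DN}
A. Dahlqvist, J.R. Norris:
\textit{Yang--Mills measure and the master field on the sphere},
Commun. Math. Phys. \textbf{377} (2020), 1163--1226.

\bibitem{DHK}
B.K. Driver, B.C. Hall, T. Kemp:
\textit{The large-$N$ limit of the Segal--Bargmann transform on $\mathbb U_N$},
J. Funct. Anal. \textbf{265} (2013), 2585--2644.

\bibitem{EK}
T. Eguchi, H. Kawai:
\textit{Reduction of dynamical degrees of freedom in the large-$N$ gauge theory},
Phys. Rev. Lett. \textbf{48} (1982), 1063--1066.

\bibitem{GP}
F. Golse, T. Paul:
\textit{Empirical measures and quantum mechanics: applications to the mean-field limit},
Commun. Math. Phys. \textbf{369} (2019), 1021--1053.

\bibitem{HS}
M.B. Halpern, C. Schwartz:
\textit{The algebras of large $N$ matrix mechanics},
arXiv:hep-th/9809197.

\bibitem{tHooft}
G. 't Hooft:
\textit{A planar diagram theory for strong interactions},
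Nucl. Phys. B \textbf{72} (1974), 461--473.

\bibitem{JS}
A. Jevicki, B. Sakita:
\textit{Loop-space representation and the large-$N$ behavior of the one-plaquette Kogut--Susskind Hamiltonian},
Phys. Rev. D \textbf{22} (1980), 467.

\bibitem{KS}
J. Kogut, L. Susskind:
\textit{Hamiltonian formulation of Wilson's lattice gauge theories},
Phys. Rev. D \textbf{11} (1975), 395--408.

\bibitem{LSHOH}
N. Lashkari, D. Stanford, M. Hastings, T. Osborne, P. Hayden:
\textit{Towards the fast scrambling conjecture},
arXiv:1111.6580.

\bibitem{Lemoine}
T. Lemoine:
\textit{The heat-kernel master field on $\mathbb Z^d$ at strong coupling},
arXiv:2606.28945.

\bibitem{Levy}
T. L\'evy:
``The master field on the plane'',
Ast\'erisque \textbf{388} (2017).

\bibitem{LR}
E.H. Lieb, D.W. Robinson:
\textit{The finite group velocity of quantum spin systems},
Commun. Math. Phys. \textbf{28} (1972), 251--257.

\bibitem{LO}
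A. Lucas, A. Osborne:
\textit{Operator growth bounds in a cartoon matrix model},
J. Math. Phys. \textbf{61} (2020), 122301.

\bibitem{MdlS}
M. Magee, M. de la Salle:
\textit{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations},
arXiv:2409.03626.

\bibitem{PP}
A.M. Perelomov, V.S. Popov:
\textit{Casimir operators for semisimple Lie groups},
Math. USSR Izv. \textbf{2} (1968), 1313--1335.

\bibitem{SS}
Y. Sekino, L. Susskind:
\textit{Fast scramblers},
J. High Energy Phys. \textbf{10} (2008), 065.

\bibitem{SZZ}
H. Shen, R. Zhu, X. Zhu:
\textit{A stochastic analysis approach to lattice Yang--Mills at strong coupling},
Commun. Math. Phys. \textbf{400} (2023), 805--851.

\bibitem{Witten}
E. Witten:
\textit{The $1/N$ expansion in atomic and particle physics},
in ``Recent Developments in Gauge Theories'', Plenum, New York, 1980.

\bibitem{Yaffe}
L.G. Yaffe:
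\textit{Large $N$ limits as classical mechanics},
Rev. Mod. Phys. \textbf{54} (1982), 407--435.

\end{thebibliography}
\end{document}
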